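\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{Remark}[theorem]{Remark}
\newtheorem*{Question*}{Question}
\newtheorem{Question}{Question}
\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\Q{\mathbb{Q}}\def\D{\mathbb{D}}
\def\diff{\operatorname{Diff}}\def\err{\operatorname{err}}
\def\Hom{\operatorname{Hom}}\def\id{\operatorname{id}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cJ{\mathcal{J}}
\def\cL{\mathcal{L}}\def\cN{\mathcal{N}}\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}\def\cS{\mathcal{S}}\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}\def\cZ{\mathcal{Z}}

\begin{document}
\title{Homoclinic classes with a robust gap in their ergodic measures}
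\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On every closed manifold of dimension at least $13$, and for every large or infinite $r$, we build a $C^r$-open set of diffeomorphisms with a homoclinic class on which the closure of the set of ergodic measures is disconnected. Bonatti and Zhang asked whether this closure is convex for $C^r$-generic diffeomorphisms; in high regularity the answer is therefore no. The same classes carry an ergodic measure which is not a limit of periodic measures of the class.

The examples come from a finite system of polynomial maps which simulates itself at a smaller scale and, in doing so, corrects every small smooth perturbation.
\end{abstract}

\section{\textbf{Introduction}}
\subsection{General setting}

By a theorem of Sigmund \cite{Si}, the periodic measures of a hyperbolic basic set are dense in its invariant measures. The reason is that any two pieces of orbit can be glued, at a cost in time which is negligible compared with their lengths. Outside uniform hyperbolicity, the role of basic sets is played by homoclinic classes, and one would like to know how much of this survives on them.

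There are many positive results. Katok \cite{Ka} approximates hyperbolic ergodic measures by periodic ones. For $C^1$-generic diffeomorphisms, Ma\~n\'e \cite{Ma} does so for all ergodic measures, and Abdenur, Bonatti and Crovisier \cite{ABC} recover the whole of Sigmund's theorem on isolated homoclinic classes. Its validity on every homoclinic class of a $C^1$-generic diffeomorphism is conjectured in \cite{ABC,Bo}. Bonatti and Zhang \cite{BZ} work in an open and dense set of partially hyperbolic diffeomorphisms with one dimensional center, minimal strong foliations and saddles of both indices. There, every ergodic measure is a limit of periodic measures, and the closure of the ergodic measures is a union of two convex sets which intersect.

On particular classes Sigmund's theorem fails, see \cite{DHRS,LOR,BBG}. These examples depend on a coincidence, such as a heterodimensional cycle between two given saddles, which a small perturbation removes. This led to the following problem.

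\begin{Question*}[Bonatti--Zhang \cite{BZ}]
For a $C^r$-generic diffeomorphism, do the ergodic measures of each homoclinic class have a convex closure?
\end{Question*}

In \cite{BZ} it is stated as open for every $r\geq1$. We answer it in the negative for all large $r$, including $r=\infty$. The failure holds for every diffeomorphism in an open set.

A counterexample has to forbid some gluings of orbits for all nearby diffeomorphisms at once. We do this by making the unstable manifold of a saddle enter the rest of its class only through a domain whose whole future itinerary is prescribed. Wandering domains with prescribed statistics were obtained by Colli--Vargas \cite{CV} and Kiriki--Soma \cite{KS} through infinite sequences of perturbations, which give dense sets of examples. Berger's parablenders \cite{Be,BB} produce wild phenomena in generic families. Here we need an open set, so the system itself must make the successive adjustments.

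The main ideas for this are borrowed from outside smooth dynamics. A hierarchy of error-correcting self-simulations was introduced by G\'acs \cite{Ga} for cellular automata; see \cite{DRS} for tilings and \cite{DST} for a recent quantum version. Cancelling a systematic error by repeating it in several frames is the principle of composite pulses and dynamical decoupling \cite{BHC,KL}. We compute in registers which are already occupied, and undo the computation afterwards, in the spirit of \cite{Ben,BC}. In dynamics, the realization of prescribed maps as renormalized iterates goes back to the universal maps of Turaev \cite{Tu}.

\section{Precise statement of the results}

\subsection{Main result}
The \emph{homoclinic class} $H(p,f)$ of a hyperbolic periodic point $p$ is the closure of the set of its transverse homoclinic points. Spaces of measures carry the weak$*$-topology.

\begin{mainthm}\label{thmA}
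There is an integer $r_0$ with the following property. Let $M$ be a closed manifold of dimension at least $13$ and let $r_0\leq r\leq\infty$. There are a non-empty open set $\cU\subset\diff^r(M)$, a hyperbolic fixed point $p_f$ depending continuously on $f\in\cU$, a continuous function $\varphi\colon M\to[0,1]$ and $c>0$ such that, for every $f\in\cU$:
\begin{enumerate}
\item every ergodic measure $\nu$ on $H(p_f,f)$ satisfies $\int\varphi\,d\nu=0$ or $\int\varphi\,d\nu\geq c$;
\item every periodic measure $\nu$ on $H(p_f,f)$ satisfies $\int\varphi\,d\nu\geq c$;
\item some ergodic measure $\nu$ on $H(p_f,f)$ satisfies $\int\varphi\,d\nu=0$.
\end{enumerate}
\end{mainthm}

Since $\nu\mapsto\int\varphi\,d\nu$ is continuous and affine, we get:

\begin{corollary}
For every $f\in\cU$, the closure of the set of ergodic measures on $H(p_f,f)$ is disconnected, hence not convex, and the invariant measures of the class do not form a Poulsen simplex. Some ergodic measure of the class is not a limit of periodic measures of the class.
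\end{corollary}

In particular, the conjecture of \cite{ABC,Bo} becomes false when $C^1$ is replaced by $C^r$ with $r\geq r_0$.

\begin{Remark}
If $\dim M\geq14$, the class can be taken partially hyperbolic, with non-trivial strong bundles and a center of dimension $12$ (Remark~\ref{r.ph}). We have not computed $r_0$, nor tried to lower the dimension. Our method says nothing about the case $r=1$.
\end{Remark}

\begin{Question}
What is the smallest $r$ for which Theorem~\ref{thmA} holds? Does it hold with a one dimensional center?
\end{Question}

\subsection{A result in the semi-local setting}
A \emph{polynomial system} is a finite directed graph, whose vertices are called \emph{states}, together with a compact box $\Omega_e\subset\R^6$ and a polynomial map $g_e\colon\R^6\to\R^6$ for each edge $e$. The boxes of the edges leaving a given state are pairwise disjoint.

The maps $g_e$ need not be invertible. To turn them into diffeomorphisms we shall add a variable $s\in I=[-1,1]^m$. An \emph{$\varepsilon$-perturbation} of the system is a family of maps
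$$F_e(z,s)=\big(g_e(z)+X_e(z,s),\,S_e(z,s)\big),\qquad(z,s)\in\Omega_e\times I,$$
where $X_e$ and $S_e$ have $C^r$ norm at most $\varepsilon$. A point $w_0$ \emph{follows} a path $e_0e_1\dots$ if $w_i\in\Omega_{e_i}\times I$ for all $i$, where $w_{i+1}=F_{e_i}(w_i)$.

\begin{mainthm}\label{thmB}
There is an integer $r$ such that, for every $m$, one can find a polynomial system, numbers $\varepsilon,c>0$, a set of edges called \emph{marked}, and an infinite path $\xi$ starting at a state with no incoming edge, with these properties.
\begin{enumerate}
\item For every $\varepsilon$-perturbation, every point of $[-1,1]^6\times I$ follows $\xi$.
\item In every initial segment of $\xi$ the proportion of marked edges is at least $c$.
\item The path $\xi$ has arbitrarily long segments with no marked edge.
\item Let $\zeta$ be a bi-infinite path which is a limit of shifts of $\xi$ by times tending to $+\infty$. Then $\zeta$ is not periodic, and each marked position of $\zeta$ lies in arbitrarily long segments where the proportion of marked edges is at least $c$.
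\end{enumerate}
\end{mainthm}

The system is a program acting on $z\in\R^6$. It simulates each of its own steps on a small window around $z=0$. Rescaling the window amplifies the low order terms of a perturbation and damps the others. So only polynomial perturbations matter, and Section~\ref{s.words} gives sequences of instructions which cancel them to first order. The program is written in Section~\ref{s.program}. A perturbation may differ from one line of the program to the next, which would defeat the cancellation. In Section~\ref{s.contraction} we show that a few rounds of simulation make it regular enough to be cancelled. Theorem~\ref{thmA} is deduced in Section~\ref{s.class}.

\section{Preliminaries}

\subsection{Conventions}
We use a large integer $r$ and then a small number $\kappa=2^{-\ell}$. The letter $C$ denotes \emph{absolute} constants, independent of $r$, $m$ and $\ell$, which may change from line to line. The constants in $O(\cdot)$ may depend on $r$ and $m$. Every estimate is meant for $r$ larger than an absolute constant and $\ell$ large in terms of $r$ and $m$. In particular $\ell^{O(1)}\leq\kappa^{-1/100}$. A quantity is \emph{negligible} if it is at most $\kappa^{r/5-C}$. A negligible quantity multiplied by $\kappa^{-C}$ is still negligible.

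\subsection{Taylor remainders}
\begin{lemma}\label{l.taylor}
Let $\|X\|_{C^r}\leq1$, and let $T$ be the Taylor polynomial of degree $r-1$ of $X$ at a point $x$. If $\|y-x\|_{C^r}=O(\kappa^{1/3})$, then $\|(X-T)\circ y\|_{C^r}=O(\kappa^{r/3})$.
\end{lemma}
\begin{proof}
Each term of the chain rule is the product of $D^k(X-T)\circ y=O(\kappa^{(r-k)/3})$ and of $k$ derivatives of $y$.
\end{proof}

\subsection{Two algebraic facts}
\begin{lemma}\label{l.monoid}
An additive submonoid of $\Q^d$ which generates a dense convex cone in $\R^d$ is a group, and it spans $\R^d$.
\end{lemma}
\begin{proof}
The cone is $\R^d$. If $v$ is in the monoid, then $-v$ is a non-negative rational combination of its elements. So the monoid contains $-qv$ for some integer $q\geq1$, and also $-v=-qv+(q-1)v$.
\end{proof}

The homogeneous vector fields of degree $k\geq1$ on $\R^6$ form the sum of two non-isomorphic irreducible $GL_6$-modules: the divergence free fields and the multiples of the radial field. The fields $z_1^2\partial_1$ and $[z_1^k\partial_2,z_2^2\partial_2]=2z_1^kz_2\partial_2$ belong to neither. Hence:

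\begin{lemma}\label{l.fields}
The linear conjugates of $z_1^2\partial_1$ span the quadratic fields. For $k\geq2$, the brackets of fields of degrees $2$ and $k$ span the homogeneous fields of degree $k+1$.
\end{lemma}

\subsection{The Solovay--Kitaev theorem}
\begin{theorem}[see \cite{DN}]\label{t.sk}
Consider a finite symmetric set generating a dense subgroup of $SO(3)$. Every element of $SO(3)$ is within $\eta$ of a product of $O(\log^4(1/\eta))$ elements of this set, for $0<\eta<1/2$.
\end{theorem}

\section{Words which cancel a polynomial perturbation}\label{s.words}

Let $\D=\Z[1/10]$. A \emph{gate} is the identity, or a map of $\R^6$ which replaces one coordinate $z_i$ by one of
$$-z_i,\quad2^{\pm1}z_i,\quad5^{\pm1}z_i,\quad z_i\pm1,\quad z_i\pm z_j,\quad z_i\pm z_j^3,\quad z_i^2\qquad(j\neq i).$$
The last one is the \emph{squaring} gate. The affine gates generate $GL_6(\D)\ltimes\D^6$.

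An \emph{alphabet} is a finite directed graph, whose vertices are \emph{modes} and whose edges are \emph{letters}. Each letter $\alpha$ has a gate $g_\alpha$ and an integer \emph{duration} $d_\alpha\geq1$. Some letters with identity gate may be \emph{restricted} to a half-space $\{\pm z_i\geq1\}$. We assume that every gate labels a letter, and that any two modes, equal or not, are joined by a non-empty path of unrestricted identity letters.

A \emph{word} is a path $w=\alpha_0\dots\alpha_{k-1}$. Put $\psi_i=g_{\alpha_{i-1}}\circ\dots\circ g_{\alpha_0}$ and $t_i=d_{\alpha_0}+\dots+d_{\alpha_{i-1}}$. The word is \emph{admissible} at $x\in\D^6$ if, along the points $\psi_i(x)$, the restrictions hold and only powers of $2$ get squared. The jets of the $\psi_i$ and of their inverses then have coefficients in $\D$.

Fix a base mode. A \emph{loop} is a word from this mode to itself, admissible at $0$, with $\psi_k(0)=0$. It is \emph{null} if the $(r+1)$-jet of $\psi_k$ at $0$ is the identity.

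A \emph{noise} $X$ assigns to each letter a polynomial map $X_\alpha(t,z)\in\R^6$. It is \emph{stationary} if it does not depend on the time $t$. The \emph{error} of $w$ is the vector field
$$\err_w(X)=\sum_{i<k}(D\psi_{i+1})^{-1}\,X_{\alpha_i}(t_i,\psi_i).$$
It is the first order effect of replacing $g_\alpha$ by $g_\alpha+X_\alpha$, pulled back to the start of the word. If $Y_v(t,z)$ is a polynomial for each mode $v$, its \emph{coboundary} is the noise
$$(\partial Y)_\alpha=Y_{v'}(t+d_\alpha,g_\alpha(z))-Dg_\alpha(z)\,Y_v(t,z)\qquad(\alpha\colon v\to v').$$
Then $\err_w(\partial Y)=\psi_k^*Y(t_k)-Y(0)$. If $\partial Y=0$ then $Y=0$: the identity letters show that $Y$ depends on neither the time nor the mode, the translations that it is constant, and the sign changes that it vanishes.

Let $\cJ$ be the space of $r$-jets at $0$ of vector fields, and let $j^r$ be the projection to it.

\begin{proposition}\label{p.words}
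Fix an alphabet, a base mode, and a finite dimensional normed space $\cT$ of noises. There are integers $L$ and $K$ with the following property. Let $R_0=\ell^{O(1)}$ be a multiple of $L$ with $R_0\geq\ell^K$. Let $\lambda\colon\cT\to\cJ$ be linear, with $\|\lambda\|\leq\kappa^{-5/2}$, and assume that
$$\lambda(\partial Y)=j^r\big(Y(R_0)-Y(0)\big)\quad\text{at the base mode, whenever }\partial Y\in\cT.$$
Then there is a null loop $w$ of duration $R_0$ such that $\|j^r\err_w-\lambda\|\leq\kappa^r$. Moreover, on the complex ball $|z|\leq\kappa^{1/4}$, its partial compositions satisfy
$$|\psi_i|\leq K,\qquad\|D\psi_i\|\leq K,\qquad\|(D\psi_i)^{-1}\|\leq\kappa^{-3}.$$
\end{proposition}

The rest of the section proves this.

\subsection{Loops can be inverted}
Let $\Gamma$ be the monoid of $(r+1)$-jets of loops.

\begin{lemma}\label{l.group}
$\Gamma$ is a group. For $2\leq k\leq r+1$, the homogeneous terms $h$ of degree $k$ of its elements of the form $z+h(z)+O(|z|^{k+1})$ form a group which spans the fields of degree $k$.
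\end{lemma}
\begin{proof}
$\Gamma$ contains $GL_6(\D)$, and all its linear parts lie in this group. Squaring at $z_1=1$ gives the element $z_1\mapsto z_1+z_1^2/2$. Conjugation by $-\id$ changes the sign of a quadratic term. So the case $k=2$ follows from Lemmas~\ref{l.monoid} and~\ref{l.fields}.

Assume the statement up to degree $k$. Take $x,y\in\Gamma$ tangent to the identity, with terms $h$ of degree $2$ and $h'$ of degree $k$ as in the statement. By the induction hypothesis, $\Gamma$ contains inverses $\bar x,\bar y$ modulo terms of degree $k+1$. These terms are central modulo higher ones. So $x^ny^n\bar x^n\bar y^n$ is the identity up to degree $k$, and its term of degree $k+1$ is $\pm n^2[h,h']+O(n)$. The same two lemmas give the statement in degree $k+1$. Finally, we invert an element of $\Gamma$ degree by degree.
\end{proof}

If $\gamma=z+h+\dots$ and $v$ is a constant field, then $\gamma^*v=v-\partial_vh+\dots$. Therefore:
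\begin{equation}\label{e.span}
\text{finitely many fields $\gamma^*\partial_j$, with $\gamma\in\Gamma$, span $\cJ$.}
\end{equation}
This remains true if each $\gamma$ is replaced by a positive power, since we may take $\gamma=\id$ together with elements tangent to the identity.

\subsection{Null loops detect everything except coboundaries}
\begin{lemma}\label{l.rigid}
Let $X$ be a stationary noise such that $\err_w(X)(0)=0$ for every null loop $w$. Then $X=\partial Y$ with $Y$ stationary.
\end{lemma}
\begin{proof}
Consider two words with the same initial and final modes, admissible at $x$, and with the same $(r+1)$-jet at $x$. By Lemma~\ref{l.group}, a common prefix and a common suffix turn both into null loops. So their errors agree at $x$. We use this at Zariski dense sets of points, to get identities between rational fields.

Join the base mode to each other mode by unrestricted identity letters, and subtract a coboundary so that these paths have no error. Then all identity letters have zero noise, and the noise of a letter depends only on its gate.

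The unit translations commute, so their noises form a closed discrete $1$-form with polynomial coefficients. Such a form is exact. After subtracting a coboundary, the translations have zero noise. A linear gate conjugates the translations of $10\Z^6$ to integer translations, so its noise is periodic, hence constant. Subtracting the coboundary of a constant, we make $-\id$ error free. Linear gates commute with $-\id$, so all affine gates now have zero noise.

If $g\circ\gamma=\gamma'\circ g$ with $\gamma,\gamma'$ error free, then $E=(Dg)^{-1}X_g$ is invariant under $\gamma$. Let $g$ add $z_2^3$ to $z_1$. Use the translations in $z_k$ for $k\neq2$, the dilations in $z_k$ for $k\geq3$, and $(z_1,z_2)\mapsto(8z_1,2z_2)$. They give $E=\beta z_2^3\partial_1+\beta'z_2\partial_2$. Invariance under $z_3\mapsto z_3+z_2$ gives $\beta'=0$. The third iterated commutator of $g$ with the unit translation in $z_2$ is the translation of $z_1$ by $\pm6$, and its error is $\pm6\beta\partial_1$. So $\beta=0$, and all invertible gates have zero noise.

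Let $g$ square $z_1$. Translations and dilations in the other coordinates, and $z_1\mapsto2z_1$, give $E=\beta z_1\partial_1$. The map $\gamma\colon z_2\mapsto z_2+3z_1^2$ is a product of invertible gates, and $g\circ\gamma=\gamma'\circ g$ with $\gamma'$ linear. So $\beta=0$.
\end{proof}

Choose a complement, defined over $\Q$, of the stationary coboundaries in the stationary noises. By descending induction on the degree in $t$, every noise is $\partial Y+X'$, where the coefficients of the powers of $t$ in $X'$ lie in this complement, and $Y,X'$ depend linearly on the noise. For noises in $\cT$, the degree of $X'$ in $t$ is bounded by some $d$. Its coefficients lie in a finite dimensional subspace $\cN$ of the complement, which has a basis with integer coefficients.

By the assumption on $\lambda$, the quantity $\lambda(X)-j^r(Y(R_0)-Y(0))$ depends only on $X'$. So it suffices to approximate an arbitrary linear map, of norm $O(\kappa^{-5/2})$, from $\cN$-valued polynomials of degree at most $d$ to $\cJ$.

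Write $X(t)=(1+u)^tX(0)$, where $u$ is the forward difference operator in $t$. Such linear maps, and in particular the errors of loops, become elements of
$$W=V[u]/(u^{d+1}),\qquad V=\Hom(\cN,\cJ).$$
The errors of loops lie in the submodule $W_\D$ of elements with coefficients in $\D$. If $w$ has duration $T$, jet $\gamma$ and error $E$, and $w'$ has error $E'$, then $ww'$ has error
\begin{equation}\label{e.concat}
E+(1+u)^T\gamma^*E'.
\end{equation}

\subsection{Exact cancellation}
Consider the null loops whose error is divisible by $u^k$. Let $\Sigma_k\subset V$ be the monoid of the coefficients of $u^k$ in these errors.

\begin{lemma}\label{l.sigma}
For $0\leq k\leq d$, $\Sigma_k$ is a group which spans $V$.
\end{lemma}
\begin{proof}
Let $Z$ be the closed convex cone generated by $\Sigma_0$. Conjugating high powers of a null loop shows that $Z$ is invariant under $\Gamma$. Let $E\in\Sigma_0$. Pulling back by $2^{-n}\id$, dividing by $2^n$ and letting $n\to\infty$, we find in $Z$ the constant part $E(0)\in\Hom(\cN,\R^6)$. Using $-\id$, we find $-E(0)$ as well.

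The subspace $Z\cap(-Z)$ is $\Gamma$-invariant, and $GL_6(\D)$ spans all matrices. By Lemma~\ref{l.rigid}, the components of the maps $E(0)$ span $\cN^*$. So this subspace contains $\Hom(\cN,\R^6)$, and it is $V$ by~\eqref{e.span}. Lemma~\ref{l.monoid} settles the case $k=0$.

Let $w,\bar w$ have durations $T,\bar T$ and coefficients $v,-v\in\Sigma_k$. By~\eqref{e.concat}, the error of $w^n\bar w^n$ is divisible by $u^{k+1}$, with coefficient $-\frac12n^2(T+\bar T)v+O(n)$. So Lemma~\ref{l.monoid} applies to $\Sigma_{k+1}$.
\end{proof}

Call a loop \emph{exact} if its error is $0$ in $W$. By Lemma~\ref{l.sigma}, any null loop can be extended to an exact null loop, one power of $u$ at a time. Fix an exact null loop $w_0$ of duration $L>0$.

\begin{lemma}\label{l.exact}
Every $\gamma\in\Gamma$ has a positive power which is the jet of an exact loop.
\end{lemma}
\begin{proof}
We first show that $L\gamma^*\Sigma_k\subset\Sigma_k$ for every $\gamma\in\Gamma$. Let $w$ have duration $T$ and coefficient $v\in\Sigma_k$. Extend the null loop $\gamma w_0^T\gamma^{-1}$ to an exact one, and replace $w_0^T$ in it by $w^L$, which has the same duration. The resulting loop has coefficient $L\gamma^*v$.

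Apply this to multiples of $\nu\otimes\partial_j$, where $\nu$ runs through the dual basis of $\cN$, and to the elements of~\eqref{e.span} composed with homotheties. We find that $\Sigma_k$ contains a $\D$-module of full rank, hence $q_1V_\D$ for some integer $q_1$.

Next, there is an integer $q$ such that each element of $qW_\D$ is the error of a null loop. Indeed, suppose by descending induction on $k$ that this holds for $q'u^{k+1}W_\D$, and let $n=q'(d+1)!$. The $n$-th power of a null loop of duration $T$ multiplies its error by
$$\sum_{j<n}(1+u)^{jT}=\sum_{i\leq d}\binom n{i+1}\big((1+u)^T-1\big)^i,$$
which is divisible by $q'$. Given $E\in nq_1u^kW_\D$, there is thus a null loop $w$ such that the error of $w^n$ differs from $E$ by an element of $q'u^{k+1}W_\D$. A further loop corrects this difference.

Finally, let $w$ be a loop with jet $\gamma$, duration $T$ and error $E$. The map $A=(1+u)^T\gamma^*$ is an automorphism of the finite group $W_\D/qW_\D$. So $\sum_{j<n}A^jE\in qW_\D$ for some $n\geq1$, and a null loop placed after $w^n$ cancels its error.
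\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.words}]
We use a fixed finite list of loops. By Lemma~\ref{l.exact}, we can include exact loops for the following jets and their inverses:
\begin{itemize}
\item a contracting homothety $h$;
\item a rotation of infinite order in each coordinate plane, namely a power of the rotation with entries $3/5$ and $\pm4/5$;
\item elements $\gamma$ as in~\eqref{e.span}.
\end{itemize}
We also include $w_0$ and, for each $k,\nu,j$, a null loop $w_{k,\nu,j}$ whose error is divisible by $u^k$, with coefficient a positive integer multiple of $\nu\otimes\partial_j$. Taking powers, we make all durations multiples of $L$.

We approximate the coefficients of $u^0,\dots,u^d$ in the target, in this order. What remains to be produced at step $k$ is a sum of a bounded number of terms $\beta\,\nu\otimes\gamma^*\partial_j$. For each of them we append
$$\gamma\;h^p\;\big(\Theta_1w_{k,\nu,j}\Theta_1^{-1}\big)\big(\Theta_2w_{k,\nu,j}\Theta_2^{-1}\big)\;h^{-p}\;\gamma^{-1},$$
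read from left to right. Here $p\geq0$ is the least integer such that the ratio of $h^{-p}$ is at least $|\beta|$, and $\Theta_1,\Theta_2$ are products of our rotations in three coordinates including the $j$-th. Every vector of norm at most $2$ in $\R^3$ is a sum of two unit vectors. So, by Theorem~\ref{t.sk}, we can produce the required term within $\kappa^{r+1}$, using $O(\ell^4)$ rotations.

This does not affect the lower powers of $u$. It changes the higher ones by at most $\ell^{O(1)}(1+|\beta|)$. So all the numbers $\beta$ are at most $\ell^{O(1)}\kappa^{-5/2}$. We complete the duration to $R_0$ with copies of $w_0$.

The result is a concatenation of $\ell^{O(1)}$ loops of the list. After each of them, the linear part of the composition is a matrix from a compact subset of $GL_6(\R)$, times a scalar between $\ell^{-O(1)}\kappa^{5/2}$ and $1$. On the ball of radius $O(\kappa^{1/4})$, the derivative of each loop of the list is its linear part times $\id+O(\kappa^{1/4})$. The bounds on the $\psi_i$ follow.
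\end{proof}

By Cauchy's estimates, on the ball $|z|\leq\kappa^{1/2}$ the map of this loop is the identity, and its error is $\lambda$, up to negligible terms.

\section{A system which simulates itself}\label{s.program}

\subsection{Programs}
The states are the triples $(t,a,b)\in\{0,\dots,R-1\}^3$. We call $t$ the \emph{line} and $a,b$ the \emph{counters}. Each line has an instruction and two distinct indices $\pi_a,\pi_b\in\{1,\dots,6\}$, its \emph{slots}. The slots have no effect on the dynamics. They say in which coordinates the simulation will store the counters. The instructions are the following.
\begin{itemize}
\item Apply a gate, or an \emph{erasure} $z_i\mapsto0$, which does not involve the slots. Go to line $t+1$.
\item \emph{Mark}: go to line $t+1$.
\item \emph{Jump}: go to line $\phi(t)$.
\item \emph{Test} a coordinate $z_i$ which is not a slot: go to $t+1$ if $z_i\geq1/2$, and to $t+2$ if $z_i\leq-1/2$.
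\item An instruction on one counter $c\in\{a,b\}$. Either replace $c$ by $c\pm1\bmod R$ or by $\phi^{\pm1}(c)$ and go to $t+1$; or \emph{move} its slot to a free index and go to $t+1$; or \emph{branch}, that is, go to $t+\chi(c)$ with $\chi\in\{\chi_0,\chi_1\}$.
\end{itemize}
Except for gates and erasures, the map $g_e$ is the identity. Consecutive lines of a path have the same slots, except at a move.

The \emph{type} of a line is the pair formed by its instruction and its slots. The number of types is an absolute constant, and we number them from $1$. We let $\chi_1(c)$ be the type of line $c$, and we put $\chi_0(0)=1$ and $\chi_0(c)=2$ for $c\neq0$. Distinct jumps will have distinct targets, and $\phi$ is a permutation extending the map from jumps to targets.

The \emph{outcome} of a test or a branch is the increment of $t$; the other instructions have a single outcome. Each line comes with a set of permitted outcomes, and there are edges only for these. The \emph{kind} of an edge is its type together with its outcome. An \emph{$a$-edge} is an edge whose instruction is on the counter $a$. The marked edges are those whose instruction is a mark.

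The box $\Omega_e$ is $[-\Lambda,\Lambda]^6$, cut by $\pm z_i\geq1/2$ for a test. Here $\Lambda=O(1)$ exceeds $10$ and twice the constants $K$ of Proposition~\ref{p.words} for the finitely many alphabets used below. The larger box $\Omega_e^+$ is defined in the same way with $\Lambda+1$ and $1/4$.

\subsection{The skeleton of the program}
The program begins with a \emph{prologue}: a mark at line $0$, the erasure of the six coordinates with the necessary moves, and a row of identity gates. Then comes a line $t_*$, which branches on $\chi_1(a)$. It is followed by one jump for each type, to the \emph{routine} of that type.

A point $z$ at the state $q=(t,a,b)$ is encoded as the point
$$\Psi_q(z)=\kappa^2z+\kappa\,(a\,e_{\pi_a}+b\,e_{\pi_b})\quad\text{at the state }(t_*,t,0),$$
where $\pi_a,\pi_b$ are the slots of line $t$ and $(e_i)$ is the standard basis. So the simulated line is kept in the counter $a$, and the simulated counters are stored in $\R^6$.

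A routine has a \emph{core}, which performs the simulated instruction using at most four coordinates and no instruction on $a$. Before the core, the routine moves its own slots away from these coordinates. After it, the routine replaces $a$ by the next simulated line, using increments or $\phi$. It then restores its slots and jumps into the row preceding $t_*$.

Each test or branch of the skeleton is followed by jumps to separate copies of the subsequent code. When several jumps lead to one place, as in a loop, they land on different lines of a row of identity gates preceding it.

The cores use two subroutines. Their auxiliary coordinates $z_j,z_k$ are chosen different from the simulated slots, old and new.

\smallskip
\noindent\textbf{Small translations.} To add $\pm\rho$ to $z_i$, where $\rho\in[\kappa^2,1]$ is a power of $2$, let $B$ be the word: multiply $z_j$ by $\rho$, add $\pm z_j$ to $z_i$, divide $z_j$ by $\rho$. Take the commutator of $B$ with the unit translation in $z_j$. The partial compositions are affine, with bounded coefficients, and the inverses of their linear parts are $O(\kappa^{-2})$.

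\smallskip
\noindent\textbf{Reading a sign.} Let $R'=\ell^{O(1)}$ be a power of $2$ larger than $R$ and $\Lambda+1$. Let $\rho$ be $\kappa R'$ or $\kappa^2R'$, and suppose that $1/(4R')\leq|z_i/\rho|\leq1$. We want to branch on the sign of $z_i$ without ever magnifying its variations. We use
$$H(x,y)=\Big((1-\beta^2)\frac{3x-x^3}2+\beta y,\ \beta x\Big),\qquad\beta=\frac1{16}.$$
This map is odd and fixes $(1,\beta)$. On the complex bidisc of radius $1/10$ around this point, it contracts the sup norm by a factor $1/2$. The region $0<x\leq1.1$, $0\leq y\leq0.07$ is forward invariant. In it, $x$ is multiplied by at least $1.09$ as long as $x\leq0.9$, and afterwards the orbit enters the bidisc.

So the points of $\pm[1/(4R'),1]\times\{0\}$ enter the interior of one of the two bidiscs within $O(\log R')$ steps. The same holds on a complex neighborhood of these segments of radius $\ell^{-O(1)}$. On this neighborhood, the first coordinate $x_N$ of $H^N$, for $N=10\ell$, satisfies
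\begin{equation}\label{e.flat}
|x_N\mp1|\leq\ell^{O(1)}\kappa^{10}.
\end{equation}
In the variables $(x,y)=(z_i,z_j)/\rho$, the map $H$ is a word of $O(\ell)$ invertible gates. To add a multiple of $\rho^{-2}z_i^3$ to $z_j$, one contracts $z_j$ first, applies cubic gates, and expands it back. The subroutine is:
\begin{itemize}
\item[(a)] multiply $z_j$ by $\kappa$ and $z_k$ by $\rho$; apply $H^N$; add $z_i$ to $z_k$; apply $H^{-N}$; divide $z_j$ by $\kappa$;
\item[(b)] divide $z_k$ by $\rho$; test $z_k$; subtract $\pm1$ from $z_k$ according to the outcome;
\item[(c)] undo the gates of (b);
\item[(d)] undo the gates of (a).
\end{itemize}
At the end of (b) the point is $z+(x_N\mp1)e_k$. At the end of (d) it is $z$ again, and the program has branched.

\smallskip
\noindent\textbf{The cores.}
\begin{itemize}
\item A linear gate is simulated by itself, and a unit translation by a small translation of length $\kappa^2$.
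\item For $z_i\mapsto z_i\pm z_j^3$: multiply $z_i$ by $\kappa^4$, apply the gate, and divide $z_i$ by $\kappa^4$. For $z_i\mapsto z_i^2$: apply the gate and divide $z_i$ by $\kappa^2$.
\item For an erasure: multiply $z_i$ by $\kappa^r$.
\item For a jump the core is empty. For a test: read the sign of $z_i$, with $\rho=\kappa^2R'$.
\item For an instruction on a counter stored in $z_i$, first load it into $b$: while $z_i-\kappa/2$ is positive (read with $\rho=\kappa R'$), subtract $\kappa$ from $z_i$ and increment $b$. Unless the instruction is a move, apply it to $b$. Then, while $b\neq0$, decrement $b$ and add $\kappa$ to the coordinate of the new slot.
\item For a mark: execute a row of $\ell^3R_0$ marks and increment $b$, and repeat until $b=0$ again. The integer $R_0$ is fixed below.
\end{itemize}
Apart from the rows of marks, the skeleton has $O(\ell^2)$ lines.

\subsection{Insertion of the correcting words}
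The cores which simulate instructions on $a$ are left as they are. We call them the \emph{raw} cores. Every other part of the way from $t_*$ back to $t_*$ is cut into \emph{blocks}, and next to each block we insert a \emph{correcting word}. The blocks are:
\begin{itemize}
\item a small translation, a step (b), or a branch with the jump following it; the word is placed after the block;
\item a step (c), or any other jump with the identity gates on which it lands; the word is placed before the block;
\item any other single line; the word is placed after it, and a squaring gate gets one word on each side.
\end{itemize}
Each outcome has its own block and its own word.

Each correcting word occupies exactly $R_0$ lines, where $R_0=\ell^{O(1)}$ is allowed by Proposition~\ref{p.words} for all our alphabets. So $R\leq\ell^4R_0^2$. We can fix $R'$, and then all the line numbers of the skeleton, before choosing these words.

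The \emph{basic alphabet} has the pairs of slots as modes. Its letters are the gates allowed in each mode and the moves, all of duration $1$. The \emph{alphabet of a block} consists of one copy of it, or of two copies if the block changes the value of a counter. To this we add the other instructions occurring in the block, with their outcomes. A change of a counter and its inverse join the two copies. A test gives a restricted letter. The duration of a test or a branch is its outcome. A jump gives two letters, of durations $1$ and $2$.

A loop in this alphabet can be written as a piece of program, the time being the line number. Skipped lines get no edges, and tests and branches get only the intended outcome. A branch has this outcome, since its counter has the same value as in the block.

We use noises of degree at most $r$ in $t$ and in $z$. On the basic alphabet, choose a linear projection $\Pi$ of these noises onto those which are coboundaries. We choose it so that \emph{the noises supported on the moves of the slot $\pi_a$ are sent to noises with the same property}. This is possible for any two subspaces of a vector space. Define $Y=Y(X)$ by $\partial Y=\Pi X$.

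For a noise $X$ on the alphabet of a block, define $Y$ in this way on each copy, and put $X^\circ=X-\partial Y$. If $X$ is a coboundary, then $X^\circ=0$. If the two jump letters have noises $N_1,N_2$, we attribute to a jump from $t$ to $t'$ the noise
\begin{equation}\label{e.jump}
N_1(t)+\sum_{j=t}^{t'-2}\big(N_2(j)-N_1(j)\big),
\end{equation}
the sum being extended to all $t'$ as a polynomial. If $N_i(t)=P(t)+P'(t+i)$ for $i=1,2$, this equals $P(t)+P'(t')$.

Let $E(X)$ be the first order effect of $X^\circ$ along the block, transported to the side where the word is placed. It is a polynomial vector field. For the squaring gate $g$, write instead $X^\circ=Dg\,E+E'\circ g$, with $E,E'$ polynomial and linear in $X^\circ$, and use $E$ before and $E'$ after. Such a decomposition exists because the $i$-th component of $X^\circ$ is a multiple of $z_i$ plus a polynomial in the other coordinates.

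In all cases $\|E(X)\|\leq\ell^{O(1)}\kappa^{-2}\|X\|$. Indeed, when a block has several lines, the maps from the side of the word to its intermediate positions are affine with bounded coefficients, and the inverses of their linear parts are $O(\kappa^{-2})$. For a word starting at line $t_0$, we apply Proposition~\ref{p.words}, with the time shifted by $t_0$, to
$$\lambda(X)=j^r\big(Y(t_0+R_0)-Y(t_0)-E(X)\big).$$
We obtain the following property.
\begin{equation}\label{e.cancel}
\begin{minipage}{0.84\textwidth}
\emph{The first order effect of $X^\circ$ along a block and its correcting words is negligible relative to $\|X\|$, as long as these words are entered at points $|z|\leq\kappa^{1/2}$.}
\end{minipage}
\end{equation}
The program, and with it $\phi$ and $\chi_1$, is now defined.

\subsection{The simulating paths}
Let $e$ be an edge from $q=(t,a,b)$ to $q^+=(t^+,a^+,b^+)$. The routine of its type gives a path $\sigma(e)=e_0\dots e_{n-1}$ from $(t_*,t,0)$ to $(t_*,t^+,0)$, with $n=\ell^{O(1)}$. The construction gives:
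\begin{enumerate}
\item[(S1)] The lines, the outcomes and the values of the second counter along $\sigma(e)$ depend only on the kind of $e$ and on $(a,b)$. They do not depend on $a$ unless $e$ is an $a$-edge.
\item[(S2)] Along $\sigma(e)$, the first counter equals $t$ plus a constant, or $t^+$. Which of these holds at a given step is determined by the data in (S1).
\item[(S3)] A raw core contains no $a$-edge and no move. It starts and ends with counters $(t,0)$, and its effect on $\R^6$ is a translation.
\item[(S4)] If $e$ is not marked, $\sigma(e)$ has no marked edge and has length $O(R\ell^2R_0)$. If $e$ is marked, $\sigma(e)$ has $\mu\geq R\ell^3R_0$ marked edges, with $\mu$ independent of $e$.
\end{enumerate}

Define the \emph{reference orbit} $y_0=\Psi_q(z),y_1,\dots,y_n=\Psi_{q^+}(g_e(z))$ as follows. It is the orbit along $\sigma(e)$, except that we reset it at the end of each correcting word to its value at the start of the word, and that we set the erased coordinate to $0$ at the end of the core of an erasure. Put $A_{j,i}=Dg_{e_{j-1}}(y_{j-1})\cdots Dg_{e_i}(y_i)$.

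We let $z$ range over the complex polydisc of radius $\kappa^{-1/4}$, except when $e$ is a test. In that case it ranges over a complex neighborhood of $\Omega_e^+$ of radius $\ell^{-O(1)}$. If $e$ is not an $a$-edge, we also let the number $a$ in $\Psi_q$ range over the complex disc of radius $\kappa^{-1/4}$.

\begin{lemma}\label{l.reference}
On this domain the $y_i$ are holomorphic, with images of diameter at most $\kappa^{1/2}$. The correcting words are entered at points of norm at most $\kappa^{1/2}$, the resettings are negligible, and $\|A_{j,i}\|\leq\kappa^{-C}$ for $i\leq j$. For real values of the variables, $y_i$ lies in $\Omega_{e_i}$, at distance at least $1/4$ from its boundary.
\end{lemma}
\begin{proof}
Consider the skeleton first. Outside small translations and steps (b) and (c), all positions are $O(\kappa^{3/4})$. Inside them, the positions are images of such points by affine maps with bounded coefficients; for (b) and (c) we use~\eqref{e.flat}. When a sign is read, the initial point $(x,y)$ is in the neighborhood where~\eqref{e.flat} holds, because $y=O(\kappa^{3/4})$ and the imaginary part of $x$ is small enough. The tests take place at $z_k=\pm1+O(\kappa^{3/4})$.

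Each subroutine has derivative $\id$. Inside a subroutine, or a core without loops, the derivatives are at most $C^N\kappa^{-C}\leq\kappa^{-C'}$, with $C'$ absolute. The correcting words are controlled by Proposition~\ref{p.words}, and each complete one has derivative $\id$ up to a negligible term.
\end{proof}

\section{The simulation contracts perturbations: Proof of Theorem~\ref{thmB}}\label{s.contraction}

\subsection{The linearized simulation}
Let $X=(X_e)$ be a family of $C^r$ maps $\Omega_e\to\R^6$. Define, on $\Omega_e^+$,
$$(\cL X)_e=\kappa^{-2}\sum_{i<n}A_{n,i+1}\,X_{e_i}\circ y_i.$$
By Lemma~\ref{l.reference} and Cauchy's estimates, $\|\cL\|\leq\kappa^{-C}$ in the $C^r$ norm.

For a family $Y=(Y_q)$ of polynomial fields of degree $O(1)$, write $(\partial Y)_e=Y_{q^+}\circ g_e-Dg_e\,Y_q$. The sum defining $\cL\partial Y$ telescopes, so that
\begin{equation}\label{e.cob}
\cL\partial Y=\partial Y'+\text{a negligible term},\qquad Y'_q=\kappa^{-2}Y_{(t_*,t,0)}\circ\Psi_q.
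\end{equation}

\begin{proposition}\label{p.linear}
There is an absolute integer $k$ such that, if $\|X\|_{C^r}\leq1$, then $\|\cL^kX-\partial Y\|_{C^r}\leq\kappa$ for some $Y$ of degree $O(1)$ with $\|Y\|\leq\kappa^{-C}$.
\end{proposition}

\begin{proof}
We consider the following forms of families. All polynomials have degree at most $r$ in $z$, in $t$, in $t^+$, in $a$ and in $a^+$. The \emph{size} of a family of a given form is the largest coefficient in its expression, measured in the $C^r$ norm when it is a function of $z$.
\begin{itemize}
\item[$\cS$:] arbitrary families supported on the $a$-edges.
\item[$\cA$:] $X_e=A(a)+A'(a^+)$, with $A,A'$ polynomials whose coefficients are arbitrary functions of the line, the outcome, $b$ and $z$.
\item[$\cZ$:] families of form $\cA$ supported on the tests.
\item[$\cB$:] $X_e=P(t,z)+P'(t^+,z)$ on the $a$-edges, with $P,P'$ polynomials depending only on the kind and on $(a,b)$; and $X_e=0$ on the other edges.
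\item[$\cP$:] $X_e=P(t,a,z)+P'(t^+,a,z)$ on the edges which are not $a$-edges, with $P,P'$ polynomials depending only on the kind and on $b$; and $X_e=0$ on the $a$-edges.
\end{itemize}

\begin{claim}
Up to negligible terms and coboundaries of size $\kappa^{-C}$, the operator $\cL$ acts as follows on families of size $1$:
\begin{align*}
&(1)\ \text{any family}\to\cA+\cS,&&(2)\ \cS\to\cA,&&(3)\ \cA\to\cP+\cB+\cZ,\\
&(4)\ \cZ\to\cP+\cB+\cZ,&&(5)\ \cP\to\cB,&&(6)\ \cB\to0.
\end{align*}
All the resulting terms have size at most $\kappa^{-C}$. In $(4)$, the term of form $\cZ$ has size at most $\kappa$.
\end{claim}

The claim implies the proposition. After three steps, only $\cP$, $\cB$ and $\cZ$ remain. From then on, the term of form $\cZ$ is multiplied by $\kappa$ at each step, and what it contributes to $\cP$ and $\cB$ disappears two steps later. So an absolute number of steps suffices. By~\eqref{e.cob}, coboundaries stay coboundaries.

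To prove the claim we use one remark repeatedly. By Lemmas~\ref{l.taylor} and~\ref{l.reference}, we may replace each $X_{e_i}$ by its Taylor polynomial at a real point of the image of $y_i$, at a negligible cost. Then $(\cL X)_e$ is holomorphic and bounded by $\kappa^{-C}$ on the domain of Lemma~\ref{l.reference}. We only evaluate it at values of size $\ell^{O(1)}$. So, at a negligible cost, we may truncate it at degree $r$ in the variables which range over discs of radius $\kappa^{-1/4}$.

\smallskip
(1) If $e$ is not an $a$-edge, then $\sigma(e)$ does not depend on $a$, by (S1). Truncate in $a$.

(2) By (1), only $a$-edges $e$ need attention. By (S3), $X$ is met only before and after the raw core, whose derivative is $\id$. Before the core, the path does not depend on $a$ and the reference orbit is a function of $\Psi_q(z)$. After it, the path depends on $a$ only through the outcome, and the reference orbit is a function of $\Psi_{q^+}(z)$. Truncation gives a polynomial in $a$ plus a polynomial in $a^+$.

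(3) By (S1) and (S2), $(\cL X)_e$ is a polynomial in $t$ plus a polynomial in $t^+$, with coefficients depending on the kind, on $(a,b)$ and on $z$. Truncate each coefficient in $z$ if $e$ is not a test, and in $a$ if $e$ is not an $a$-edge.

(4) Since $\cZ\subset\cA$, only tests $e$ need attention. In $\sigma(e)$, tests occur only in one step (b) and in its correcting word. Their total effect at the end of (b) is a holomorphic field $E$ on the ball of radius $\kappa^{1/4}$, bounded by $\kappa^{-4}$. At that moment the reference orbit is $\Phi(z)=\Psi_q(z)+(x_N\mp1)e_k$, and steps (c) and (d) bring it back to $\Psi_q(z)$. So $(\cL X)_e=\Phi^*E$ up to a negligible term. By~\eqref{e.flat}, $\Phi^*E-\Psi_q^*E$ has size at most $\ell^{O(1)}\kappa^2\leq\kappa$. After truncation, this difference has form $\cZ$ and $\Psi_q^*E$ has form $\cP$.

(5) and (6). Let $X$ have form $\cP$ or $\cB$. For each value of $(a,b)$, it gives a noise on the basic alphabet, hence a polynomial $Y$ in $(t,z)$ for each pair of slots. This defines a field $Y_q$ at each state. By~\eqref{e.cob}, we may replace $X$ by $X^\circ=X-\partial Y$.

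At each passage through a block, $X$ gives a noise on the alphabet of the block, and~\eqref{e.jump} is its true value on the jump. So~\eqref{e.cancel} applies, and only the raw cores contribute to $\cL X^\circ$. Thus $\cL X^\circ$ is supported on the $a$-edges, up to a negligible term. Its value there is the effect of $X$ along the raw core, minus the boundary terms of $Y$ at the two ends of the core.

If $X$ has form $\cP$, it is polynomial in the first counter, and so is $Y$. This counter equals $t$ along the raw core. After truncation in $z$ we get the form $\cB$.

If $X$ has form $\cB$, it vanishes along the raw core. By the choice of $\Pi$, the coboundary of $Y$ vanishes on all gates, including the identity. So, for given slots and counters, $Y$ is independent of the line and invariant under all the gates allowed there. By (S3), the two boundary terms cancel.
\end{proof}

\subsection{The nonlinear estimate}
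Let $\theta=\kappa^{C_1}$, where $C_1$ is a large absolute constant chosen below. Let $F$ be an $\epsilon$-perturbation with $\epsilon\leq\theta^2$.

All the paths arriving at $(t_*,t,0)$ end with the same edge, which is an identity gate. Let $T_t$ be the Taylor polynomial of degree $r-1$, at $0$, of the function $S(\cdot,0)$ of that edge. For $q=(t,a,b)$, put
$$\widehat\Psi_q(z,s)=\big(\Psi_q(z),\ T_t(\Psi_q(z))+\theta s\big),$$
and define
$$(\cR F)_e=\widehat\Psi_{q^+}^{-1}\circ F_{e_{n-1}}\circ\dots\circ F_{e_0}\circ\widehat\Psi_q=(g_e+X'_e,\ S'_e).$$

\begin{lemma}\label{l.nonlinear}
If $C_1$ and then $r$ are large, $(\cR F)_e$ is defined on $\Omega_e^+\times I$, and
$$\|X'-\cL(X|_{s=0})\|_{C^r}+\|S'\|_{C^r}\leq\kappa^{-C}\theta\epsilon+\theta^{-1}\kappa^{r/5-C},$$
where $C$ does not depend on $C_1$.
\end{lemma}
\begin{proof}
Write the perturbed orbit as $(y_i+\Delta_i,s_i)$, and measure everything in the $C^r$ norm as a function of $(z,s)$. We have $\Delta_0=0$ and
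$$\Delta_j=\sum_{i<j}A_{j,i+1}\Big(X_{e_i}(y_i+\Delta_i,s_i)+\eta_i+O(\Delta_i^2)\Big),$$
where the $\eta_i$ are the negligible resettings. By induction on $j$,
$$\|\Delta_j\|\leq\kappa^{-C}\epsilon+\kappa^{r/5-C},\qquad\|s_0\|=O(\theta),\qquad\|s_j\|=O(\epsilon)\quad(j\geq1).$$
In particular the orbit stays in the domains. Replace $X_{e_i}$ by its Taylor polynomial, using Lemma~\ref{l.taylor}. This shows that $X_{e_i}(y_i+\Delta_i,s_i)-X_{e_i}(y_i,0)$ is $O(\epsilon)(\|\Delta_i\|+\|s_i\|)$ plus a negligible term. The estimate on $X'$ follows.

Since $y_{n-1}=y_n=O(\kappa^{1/2})$, the same argument shows that $\theta S'=s_n-T_{t^+}(y_n+\Delta_n)$ is at most $\kappa^{-C}\epsilon^2$ plus a negligible term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Take $k$ from Proposition~\ref{p.linear}. Choose $C_1$ large compared with all the exponents arising from $k$ applications of the estimates above. Choose $r$ so large that the negligible terms are at most $\theta^5$, and then choose $\ell$. Put $\varepsilon=\theta^3$.

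Let $F$ be an $\varepsilon$-perturbation. By Lemma~\ref{l.nonlinear}, the maps $\cR F,\dots,\cR^kF$ are $\theta^2$-perturbations. With Proposition~\ref{p.linear} we get, on the boxes $\Omega_e^+\times I$,
$$\cR^kF=(g+\partial Y,\,0)+O(\kappa\varepsilon),\qquad\|Y\|\leq\kappa^{-C}\varepsilon.$$
Change the coordinate $z$ at each state by the polynomial map $\id+Y_q$. This removes $\partial Y$ up to a term $O(\|Y\|^2)$, and leaves an $\varepsilon$-perturbation on the boxes $\Omega_e\times I$. So the procedure can be repeated forever.

We obtain $\theta^2$-perturbations $F^0=F,F^1,F^2,\dots$. If a point follows a path for $F^{j+1}$, then its encoding follows the image of this path by $\sigma$ for $F^j$.

\smallskip
Let $\omega$ be the prologue, a path from $(0,0,0)$ to $(t_*,0,0)$. For each $F^j$, every point of $[-1,1]^6\times I$ follows $\omega$. Because of the erasures, it arrives at a point of size $O(\theta^2)$. This point is the encoding of a point of $[-1,1]^6\times I$ at the state $(0,0,0)$, for $F^{j+1}$. By induction, the $F$-orbit follows
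$$\xi=\omega\,\sigma(\omega)\,\sigma^2(\omega)\cdots,\qquad\xi=\omega\,\sigma(\xi).$$
This proves item (1).

By (S4), there is $\mu'<\mu$ such that $|\sigma^j(e)|\leq(\mu')^j$ for unmarked $e$. For marked $e$, the path $\sigma^j(e)$ has $\mu^j$ marked edges. Summing a geometric series, its length is at most $B\mu^j$, with $B$ independent of $j$. The path $\omega$ starts with a marked edge. So an initial segment of $\xi$ ending inside $\sigma^j(\omega)$, with $j\geq1$, has at least $\mu^{j-1}$ marked edges, and its length is at most a constant times $\mu^j$. This proves item (2).

If $e$ is an unmarked edge of $\omega$, then $\sigma^j(e)$ has no marked edge and has length at least $2^j$. This proves item (3).

Let $\zeta$ be as in item (4). By compactness, $\zeta$ is a shift of $\sigma(\zeta')$, where $\zeta'$ is again such a limit. Iterating, each marked position of $\zeta$ lies, for every $j$, in a segment $\sigma^j(e)$ with $e$ marked. There the proportion of marks is at least $1/B$.

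Finally, $\zeta$ determines $\zeta'$. The visits to the line $t_*$ cut $\zeta$ into the paths $\sigma(e)$. Each of these reveals the line and the outcome of $e$. When this line is $t_*$, it also reveals the counter $a$ of $e$, which is loaded into the second counter, while $b=0$. This happens with bounded gaps, and the counters in between are then determined. So if $\zeta$ were periodic, $\zeta'$ would be periodic with at most half its period. This cannot go on forever.
\end{proof}

\section{Embedding in a homoclinic class: Proof of Theorem~\ref{thmA}}\label{s.class}

Let $r$ be given by Theorem~\ref{thmB} and put $r_0=r+1$. It is enough to build a $C^{r_0}$-open set which contains a smooth diffeomorphism. Let $d=\dim M\geq13$, and apply Theorem~\ref{thmB} with $m=d-7$. Write $s=(s_1,s_2)\in\R^6\times\R^{d-13}$.

\subsection{The diffeomorphism}
For each edge, consider the map
$$G_e(z,s_1,s_2)=\big(g_e(z)+\beta s_1,\ \beta z+c_e,\ \beta's_2\big),$$
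where the $c_e\in\R^6$ are small and distinct, and $0<\beta'\ll\beta\ll1$. It is an orientation preserving diffeomorphism of $\R^{d-1}$. These maps form an $\varepsilon/2$-perturbation. The images of slightly enlarged boxes $\widehat\Omega_e\supset\Omega_e\times I$ are pairwise disjoint.

Give each state its own copy of a large cube of $\R^{d-1}$, containing the relevant boxes and images. Place these copies disjointly in the interior of $W=[-1,1]^{d-1}$, by homotheties of the same ratio. Let $D_0\subset W$ be the copy of $[-1,1]^6\times I$ at the initial state of $\xi$. No image $G_e(\widehat\Omega_e)$ meets $D_0$, since that state has no incoming edge.

Let $A_0,A_1$ be diagonal affine contractions of $W$ onto disjoint subsets of its interior, with $A_0$ preserving and $A_1$ reversing the orientation. By the disc theorem \cite{Pa}, there is a diffeomorphism $h$ of $W$, isotopic to the identity with support in the interior, such that:
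\begin{itemize}
\item $F_0=h\circ A_0$ coincides with $G_e$ on each $\widehat\Omega_e$;
\item $F_1=h\circ A_1$ is a diagonal affine contraction of $W$ into the interior of $D_0$.
\end{itemize}

Now fix $\lambda$ very large. Smale's horseshoe construction gives a smooth diffeomorphism $\Phi$ of $M$, an embedded cube $Q=W\times[-3,3]$, and a compact set $K$ made of two caps glued to the faces $u=\pm3$, with the following properties. Both $K$ and $Q\cup K$ are mapped into their interiors. The set $Q\cap\Phi^{-1}(Q)$ consists of the two slabs $|u-i|\leq3/\lambda$, for $i=0,1$, on which
$$\Phi(w,u)=\big(A_iw,\ (-1)^i\lambda(u-i)\big).$$
Using the isotopy, extend $h$ to a diffeomorphism $\tilde h$ supported in the interior of $Q$, which preserves $u$ and equals $h\times\id$ for $|u|\leq2$. Put $f_0=\tilde h\circ\Phi$. On the slab $H_i=W\times\{|u-i|\leq2/\lambda\}$ we have
$$f_0(w,u)=\big(F_i(w),\ (-1)^i\lambda(u-i)\big).$$

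Let $\cU$ be a small $C^{r_0}$-neighborhood of $f_0$. Each $f\in\cU$ has a hyperbolic fixed point $p_f\in H_1$, with a one dimensional unstable manifold. On $H_0\cup H_1$, it preserves and expands a thin vertical cone field.

The unstable manifold of $p_f$ stays in $Q\cup K$, and its stable manifold avoids $K$. So the homoclinic orbits of $p_f$ stay in $Q$, and hence in $H_0\cup H_1$. The same is true of $H(p_f,f)$.

Choose a continuous function $\varphi\colon M\to[0,1]$ equal to $1$ on $H_1$. On the part of $H_0$ above $\widehat\Omega_e$, let it be $1$ if $e$ is marked and $0$ otherwise.

\subsection{The itineraries in the class}
\begin{lemma}\label{l.itinerary}
Let $f\in\cU$. Assume that $f^{-1}(x)\in H_1$ and that $f^j(x)\in H_0$ for $0\leq j<n$. Then, for these $j$, the point $f^j(x)$ lies above the interior of $\widehat\Omega_{\xi_j}$.
\end{lemma}
\begin{proof}
On $H_0$, write $f(w,u)=(F_0(w)+\alpha(w,u),\ \lambda u+\alpha'(w,u))$, where $\alpha,\alpha'$ are $C^{r+1}$-small. The graph of $\gamma\colon W\to[-2/\lambda,2/\lambda]$ is forward invariant if
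$$\gamma=\lambda^{-1}\Big(\gamma\circ\big(F_0+\alpha(\cdot,\gamma)\big)-\alpha'(\cdot,\gamma)\Big).$$
Since $\lambda$ is large in terms of $F_0$, the right hand side preserves the set of such functions with $\|\gamma\|_{C^{r+1}}\leq1$, and contracts it for the $C^0$ norm. So there is a solution with $\|\gamma\|_{C^r}\leq1$. In the coordinate $w$, the restriction of $f$ to its graph is $F_0+\alpha(\cdot,\gamma)$. For $\cU$ small, this is an $\varepsilon$-perturbation of our system.

The point $x$ lies above $D_0$. Let $y$ be the point of the graph on the same vertical. By Theorem~\ref{thmB}, $f^j(y)$ lies above $\Omega_{\xi_j}\times I$ for all $j\geq0$. For $j<n$, the $j$-th image of the segment $[x,y]$ is tangent to the vertical cone field and has its endpoints in $H_0$. By induction it is contained in $H_0$. So its horizontal diameter is as small as we wish, uniformly in $j$.
\end{proof}

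Thus a homoclinic orbit of $p_f$ is a succession of visits to $H_1$ and of runs in $H_0$, and each run has an initial segment of $\xi$ as its itinerary.

\begin{proof}[Proof of Theorem~\ref{thmA}]
We may assume $c\leq1$. Let $\nu$ be an ergodic measure on $H(p_f,f)$.

Suppose that $\nu(H_1)>0$. By item (2) of Theorem~\ref{thmB}, all the forward Birkhoff averages of $\varphi$ at a homoclinic point lying in $H_1$ are at least $c$. By continuity, this holds at every point of $H(p_f,f)\cap H_1$. So $\int\varphi\,d\nu\geq c$.

Suppose that $\nu(H_1)=0$. Then almost every orbit stays in $H_0$. Each of its finite segments is approximated by a segment of a run. So its itinerary is a path $\zeta$ as in item (4) of Theorem~\ref{thmB}. Since $\zeta$ is not periodic, $\nu$ is not a periodic measure. This proves item (2) of Theorem~\ref{thmA}.

In this second case, if $\int\varphi\,d\nu>0$, take a point with $\varphi=1$ whose forward and backward averages both converge to $\int\varphi\,d\nu$. Its averages over intervals containing $0$ have the same limit, as the length of the interval tends to infinity. By item (4) of Theorem~\ref{thmB}, this limit is at least $c$. This proves item (1).

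It remains to prove item (3). The local unstable manifold of $p_f$ is an almost vertical curve crossing both slabs. The part in $H_0$ of such a curve is mapped onto another one. The local stable manifold of $p_f$ is an almost horizontal graph over $W$, contained in $H_1$, and it meets all these curves transversally. So, for every $n$, there is a transverse homoclinic orbit with a run of length $n$.

By item (3) of Theorem~\ref{thmB}, the class therefore contains arbitrarily long orbit segments on which $\varphi=0$. Their limits give a non-empty compact invariant subset of the class on which $\varphi=0$. This subset carries an ergodic measure.
\end{proof}

\begin{Remark}\label{r.ph}
Assume $d\geq14$. Choose $\beta'$, and the contraction rate of $F_1$ in the direction $s_2$, much smaller than all the other singular values of the $G_e$ on the $\widehat\Omega_e$ and of $F_1$. By Lemma~\ref{l.itinerary}, the class lies in the region where $f$ is close to these maps, multiplied by an expansion in $u$. The cone field criterion then gives a partially hyperbolic splitting $E^{ss}\oplus E^c\oplus E^{uu}$ on the class, with dimensions $d-13$, $12$ and $1$.
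\end{Remark}

\end{document}
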